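\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Liouville type results and a priori estimates\\ for the Lane--Emden equation in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Lane--Emden equation with zero Dirichlet data is shown to have no positive solution in any Lipschitz epigraph, for all superlinear exponents up to the Sobolev one. Consequently the a priori estimate of Gidas and Spruck holds in every bounded Lipschitz domain, in the whole subcritical range. In that range the same results are proved for the $m$-Laplacian and for the semilinear heat equation.
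\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the nonexistence of nontrivial nonnegative solutions of
\begin{equation}\label{P}
\left\{\begin{array}{rl}
\A u+u^p=0 & \text{in $\Omega$}\\
u=0 & \text{in $\RN\backslash\Omega$,}
\end{array}\right.
\end{equation}
where $N\geq2$ and $\Omega=\{(x',x_N):\,x_N>\gamma(x')\}$ for a globally Lipschitz function $\gamma:\R^{N-1}\to\R$. We call such a set a \emph{Lipschitz epigraph}. The Lipschitz constant $L$ of $\gamma$ is arbitrary. The operator is $\A u=\dv DH(Du)$ where, for some $m>1$,
\begin{itemize}
\item[(H)] $H\in C^1(\RN)$ is convex, positive outside the origin, and $H(t\xi)=t^mH(\xi)$ for $t>0$.
\end{itemize}
The choice $H(\xi)=|\xi|^m/m$ gives the $m$-Laplacian $\Delta_m$, and $\Delta_2=\Delta$ is the case of main interest. We assume $p>m-1$ and denote the Sobolev exponent by
$$
p_S=\frac{Nm}{N-m}-1\quad\text{if $m<N$},\qquad p_S=+\infty\quad\text{if $m\geq N$}.
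$$

Problem \eqref{P} arises in the study of a priori estimates. Gidas and Spruck \cite{GS1,GS2} proved that for $1<p<p_S$ the positive solutions of $\Delta u+u^p=0$ in a bounded $C^1$ domain, with zero boundary values, are uniformly bounded. Their blow-up argument rests on Liouville theorems in $\RN$ and in the half-space. Other classical approaches are those of \cite{BT,FLN}, and the $m$-Laplacian in smooth domains is treated in \cite{SZ,Z}.

Less is known when the boundary is only Lipschitz. McKenna and Reichel \cite{MR} obtained bounds, even for very weak solutions, below an exponent which depends on the domain and equals $\frac{N+1}{N-1}$ in the smooth case. Dai and Qin \cite{DQ} reached $p_S$ for domains whose blow-up limits are cones. To our knowledge it was an open problem whether the Gidas--Spruck estimate holds in every bounded Lipschitz domain, even for $\Delta u+u^p=0$.

The obstacle is that a blow-up limit of a Lipschitz domain is a general Lipschitz epigraph. It need not be a cone, nor convex, nor bounded from below. The known Liouville theorems in such sets require finite energy \cite{EL}, or stability \cite{F}, or a geometry in which planes or spheres can be moved \cite{BFS,DQ,EL}. The half-space results for all exponents \cite{CLZ,DSS,LiS} use the flatness of the boundary and the monotonicity of the solution.

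\medskip

Our first result needs none of these assumptions, and no growth condition. For the Laplacian it covers the same exponents as the half-space theorem of \cite{GS2}. The notion of solution is given in Definition \ref{def} and includes classical solutions continuous up to the boundary.

\begin{theorem}\label{th1}
Let $\Omega$ be a Lipschitz epigraph and $\A=\Delta_m$. Assume either that $m-1<p<p_S$, or that $m=2$, $N\geq3$ and $p=p_S$. Then the only nonnegative solution of \eqref{P} is $u\equiv0$.
\end{theorem}

No reflection is used in the proof. In the subcritical range it therefore applies to any $H$ with the following property:
\begin{itemize}
\item[(E)] the equation $\A u+u^p=0$ has no positive bounded solution in $\RN$.
\end{itemize}

\begin{theorem}\label{th2}
Let $\Omega$ be a Lipschitz epigraph, let $m-1<p<p_S$ and assume {\rm(H)} and {\rm(E)}. Then the only nonnegative solution of \eqref{P} is $u\equiv0$.
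\end{theorem}

Property (E) holds for $\Delta_m$ whenever $m-1<p<p_S$, by \cite{GS1,SZ}. It holds for every $H$ if $(N-m)p\leq N(m-1)$, see \cite{MP}. For a general $H$ the method of moving planes is not available, even in a half-space.

\smallskip

The next theorem solves the problem stated above. Its hypotheses on $H$ are satisfied by $H(x,\xi)=\frac1m\langle A(x)\xi,\xi\rangle^{m/2}$ for any continuous, symmetric, positive definite matrix $A(x)$, since (E) is preserved by linear changes of variables.

\begin{theorem}\label{th3}
Let $U$ be a bounded Lipschitz domain and $m-1<p<p_S$. Let $H$ and $D_\xi H$ be continuous on $\overline U\times\RN$, with each $H(x,\cdot)$ satisfying {\rm(H)} and {\rm(E)}. Let $f\in C(\overline U\times[0,+\infty))$ satisfy
$$
\lim_{t\to+\infty}\frac{f(x,t)}{t^p}=a(x)>0\qquad\text{uniformly for $x\in\overline U$}.
$$
Then there is a constant $C$ such that $u\leq C$ for every nonnegative weak solution $u\in W^{1,m}_0(U)\cap L^\infty(U)$ of
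$$
\dv D_\xi H(x,Du)+f(x,u)=0\quad\text{in $U$}.
$$
\end{theorem}

We turn to the equation
\begin{equation}\label{heat}
u_t=\Delta u+u^p,
\end{equation}
for which $m=2$. Its solutions are understood to be classical in the interior and continuous up to the lateral boundary. Quittner \cite{Q} proved that \eqref{heat} has no positive solution in $\RN\times\R$ if $1<p<p_S$. Together with \cite{PQS2}, this gives universal estimates in smooth domains. We extend them to Lipschitz domains.

\begin{theorem}\label{th4}
Let $\Omega$ be a Lipschitz epigraph and $1<p<p_S$. If $u\geq0$ is a bounded solution of \eqref{heat} in $\Omega\times\R$ which vanishes on $\partial\Omega\times\R$, then $u\equiv0$.
\end{theorem}

\begin{theorem}\label{th5}
Let $U$ be a bounded Lipschitz domain and $1<p<p_S$. There is $C=C(p,U)$ such that every nonnegative solution of \eqref{heat} in $U\times(0,T)$ which vanishes on $\partial U\times(0,T)$ satisfies
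$$
u(x,t)\leq C\left(1+t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\right).
$$
In particular, blow-up is always of type I.
\end{theorem}

The proofs have some resemblance to the scheme used by Galise and Ishii \cite{GI} for fractional truncated Laplacians in a half-space. They take difference quotients of a fundamental solution in the direction $e_N$, and the convexity of the operator turns these into a one-sided inequality. This leads to a lower bound for the minima of a supersolution on balls, which is confronted with an upper bound given by a rescaled test function. A doubling property of the minima replaces the Harnack inequality.

Here the difference quotient is applied to the solution itself, and the quantity estimated from both sides is the boundary flux $\Phi$, formally $\int_{\partial\Omega}|Du|^m$. On a ball of radius $r$, convexity and a rescaled cut-off function bound $r\Phi$ by the energy. On the other hand, the minima of $u$ on balls near the boundary force a definite amount of flux, so that the energy in a layer of width $\delta r$ is at most $C\delta r\Phi$. The layer thus carries only a fraction $C\delta$ of the energy, and the rest is controlled by interior estimates.

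Several ingredients have earlier sources. The upper bound is a Rellich inequality, as used in \cite{EL}, and its derivation from one-sided translations follows Savar\'e \cite{Sa}. The lower bound is a version for supersolutions of the comparison between interior values and boundary measure in \cite{CFMS,ErL}. The final absorption argument is that of Simon \cite{Si}. The new point is that the two bounds together exclude concentration at the boundary.

\smallskip
The situation for a priori estimates is summarized below.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline \textbf{Equation} & \textbf{Earlier results} & \textbf{This paper}\\
\hline $\Delta u+u^p=0$, $p<p_S$ & $C^1$ domains \cite{GS2}, conical blow-ups \cite{DQ} & Lipschitz domains\\
\hline $\Delta u+u^p=0$, $U$ Lipschitz & small $p$ \cite{MR} & $p<p_S$\\
\hline $\Delta_m u+u^p=0$, $p<p_S$ & smooth domains \cite{Z} & Lipschitz domains\\
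\hline $u_t=\Delta u+u^p$, $p<p_S$ & smooth domains \cite{PQS2,Q} & Lipschitz domains\\
\hline
\end{tabular}
\end{center}

We leave two questions open:
\begin{enumerate}
\item the case $p=p_S$ of Theorem \ref{th1} for $m\neq2$, which would follow from the analogue of Proposition \ref{known} (iii);
\item the extension to operators without variational structure, such as those of \cite{GI}.
\end{enumerate}

Section \ref{pre} contains the interior estimates. Theorems \ref{th1}, \ref{th2} and \ref{th4} are proved in Section \ref{lio}, and Theorems \ref{th3} and \ref{th5} in Section \ref{apr}. The Appendix contains a standard stability lemma.

\bigskip
\noindent
\textbf{Notations.} $B_r(x)$ is the open ball of center $x$ and radius $r$, and $B_r=B_r(0)$. We set
$$
\alpha=\frac{m}{p-m+1},\qquad \sigma=\alpha(p+1)-N=(\alpha+1)m-N,\qquad \E=|Du|^m+u^{p+1}.
$$
Note that $\sigma>0$ if $p<p_S$ and $\sigma=0$ if $p=p_S$. In Sections \ref{pre} and \ref{lio}, unless otherwise stated, $C$ denotes constants depending only on $N,p,H,L$. Further dependence is shown by a subscript.

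\section{Some preliminaries}\label{pre}

By (H) there are constants $\lambda,\Lambda>0$ such that
\begin{equation}\label{str}
H(\xi)\geq\lambda|\xi|^m,\qquad |DH(\xi)|\leq\Lambda|\xi|^{m-1},\qquad \langle DH(\xi),\xi\rangle=mH(\xi).
\end{equation}
We write
$$
d(x)=\operatorname{dist}(x,\RN\backslash\Omega),\qquad \rho(x)=x_N-\gamma(x'),\qquad S_h=\{0<\rho<h\}.
$$
The function $\rho$ is Lipschitz with constant $\ell=\sqrt{1+L^2}$, and
\begin{equation}\label{layer}
|S_h\cap B_r(x)|\leq Chr^{N-1}.
\end{equation}
Given $x\in\Omega$, let $z\in\partial\Omega$ be a nearest boundary point and put $x^*=z-\frac12d(x)e_N$. Then
\begin{equation}\label{ext}
|x^*-x|\leq\tfrac32d(x),\qquad B_{d(x)/(2\ell)}(x^*)\cap\Omega=\emptyset .
\end{equation}
Finally, $\Omega$ is a bi-Lipschitz image of a half-space, so any $x,y\in\Omega$ are joined in $\Omega$ by a curve of length at most $C|x-y|$.

\begin{definition}\label{def}
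A solution of $\A u+g=0$ in an open set $V$ is a function $u\in W^{1,m}_{loc}(V)\cap L^\infty_{loc}(V)$ such that
\begin{equation}\label{weak}
\int\langle DH(Du),D\varphi\rangle=\int g\varphi\qquad\forall\varphi\in C^\infty_c(V).
\end{equation}
A solution of \eqref{P} is a function $u\in W^{1,m}_{loc}(\RN)\cap L^\infty_{loc}(\RN)$ which solves the equation in $\Omega$ and vanishes a.e. outside $\Omega$.
\end{definition}

\begin{remark}\label{rem}
{\rm
For a solution of \eqref{P}, identity \eqref{weak} holds for every compactly supported $\varphi\in W^{1,m}(\RN)$ vanishing a.e. outside $\Omega$. It is enough to translate $\varphi$ upwards and mollify.

A nonnegative solution in $\Omega$ which is continuous in $\overline\Omega$ and vanishes on $\partial\Omega$, once extended by zero, is a solution of \eqref{P}. To see this, test with $(u-\e)_+\eta^m$, where $\eta$ is a cut-off function, and let $\e\to0^+$.
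}
\end{remark}

We shall use the following known estimates.

\begin{proposition}\label{known}
Let $u\geq0$ solve $\A u+u^p=0$ in $B_r(y)$.
\begin{itemize}
\item[(i)] For $0<\e\leq\frac34$ one has $\inf_{B_{\e r}(y)}u\leq C_\e\inf_{B_{3r/4}(y)}u$. In a connected open set, a nonnegative solution is either positive or identically zero.
\item[(ii)] If $4s\leq r$ and $u\leq Ks^{-\alpha}$ in $B_{4s}(y)$, then
$$
\sup_{B_{2s}(y)}u\leq C_K\inf_{B_{2s}(y)}u,\qquad \int_{B_s(y)}\E\leq C_Ks^{N-m}\Big(\inf_{B_{2s}(y)}u\Big)^m.
$$
\item[(iii)] If $\A=\Delta$, $N\geq3$ and $p=p_S$, then $\int_{B_{r/4}(y)}u^{p+1}\leq C_0(N)$.
\end{itemize}
\end{proposition}

Part (i) follows from the weak Harnack inequality for supersolutions of $\A u=0$, see \cite{T}. Part (ii) follows from the Harnack inequality \cite{T} and the Caccioppoli inequality, applied to $\A u+cu^{m-1}=0$ with $0\leq c=u^{p-m+1}\leq C_Ks^{-m}$. Part (iii) is Schoen's energy estimate, see \cite{LZ}.

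We also use that bounded solutions with bounded right-hand side satisfy local H\"older estimates. These hold up to a Lipschitz portion of the boundary on which the solution vanishes, and depend only on the bounds, on the constants in \eqref{str} and on the Lipschitz constant \cite[Chapter 4]{LU}. The parabolic counterpart is in \cite[Chapter III]{LSU}.

The next lemma is the usual selection of a blow-up point, compare \cite{PQS1}.

\begin{lemma}\label{select}
Let $u\geq0$ solve $\A u+u^p=0$ near $\overline{B_s(y)}$ and suppose that $u(y)\geq(2R/s)^\alpha$. Then there is a ball $B_{\mu R}(x)\subset B_s(y)$ such that $v=\mu^\alpha u(x+\mu\,\cdot)$ solves the same equation in $B_R$, with $v(0)=1$ and $v\leq2^\alpha$.
\end{lemma}
\begin{proof}
Let $x$ maximize $(s-|x-y|)^\alpha u(x)$ in $\overline{B_s(y)}$ and set $\mu=u(x)^{-1/\alpha}$. The maximum is at least $(2R)^\alpha$, so $s-|x-y|\geq2\mu R$. In $B_{\mu R}(x)$ we then have $s-|\cdot-y|\geq\frac12(s-|x-y|)$, whence $u\leq2^\alpha u(x)$ there.
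\end{proof}

For a nonnegative solution of \eqref{P} we define
$$
u_*(x)=\inf_{B_{d(x)/2}(x)}u\qquad\text{for $x\in\Omega$}.
$$
The following proposition contains all the interior information that we need. The set $G$ is the whole of $\Omega$ in the subcritical case. In the critical case it is what remains after removing the places where $u$ concentrates.

\begin{proposition}\label{good}
Under the assumptions of Theorem \ref{th1} or \ref{th2} there are constants $\e\in(0,\frac1{72}]$ and $C$ with the following property. For every nonnegative solution of \eqref{P} there is a relatively closed set $G\subset\Omega$ such that:
\begin{itemize}
\item[(a)] $u_*\leq Cd^{-\alpha}$ in $\Omega$;
\item[(b)] $u\leq Cd(y)^{-\alpha}$ in $B_{4\e d(y)}(y)$, for every $y\in G$;
\item[(c)] for all $z\in\partial\Omega$ and $r>0$ there is a Lipschitz function $\eta:\Omega\to[0,1]$, equal to $1$ in $B_{5r/4}(z)$ and to $0$ outside $B_{3r/2}(z)$, with $|D\eta|\leq Cr^{-1}\mathbf 1_G$ a.e.
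\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Case $p<p_S$.} Here (E) holds, and we claim that $u\leq Cd^{-\alpha}$. Otherwise Lemma \ref{select} produces solutions $v_j$ in $B_{R_j}$, with $R_j\to+\infty$, $v_j(0)=1$ and $0\leq v_j\leq2^\alpha$. By the H\"older estimates and Lemma \ref{stab}, a subsequence converges to a positive bounded entire solution, against (E). We may therefore take $G=\Omega$, $\e=\frac1{72}$ and a standard cut-off function.

\smallskip\noindent
\textbf{Case $\A=\Delta$, $p=p_S$.} Property (a) follows from Proposition \ref{known} (iii), since $\alpha(p+1)=N$.

The integral of $u^{p+1}$ is now scale invariant. If $v$ is given by Lemma \ref{select} with $R=4$, then $v$ is bounded below in $B_2$ by a positive constant, by Proposition \ref{known} (ii). Hence there is $\e_0=\e_0(N)>0$ such that, whenever $\overline{B_s(x)}\subset\Omega$,
\begin{equation}\label{epsreg}
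\int_{B_s(x)}u^{p+1}\leq\e_0\quad\Longrightarrow\quad u(x)\leq(8/s)^\alpha .
\end{equation}
Set
$$
\e=\min\Big\{\frac1{72},\frac{\e_0}{576\,C_0}\Big\},\qquad
G=\Big\{y\in\Omega:\ \int_{B_{8\e d(y)}(y)}u^{p+1}\leq\e_0\Big\}.
$$
This set is relatively closed, and (b) follows from \eqref{epsreg} with $s=4\e d(y)$.

To prove (c), fix $x\in\Omega$ and write $b=d(x)$. If $y\in\overline{B_{b/8}(x)}\backslash G$, then $B_{9\e b}(y)\subset B_{b/4}(x)$, and the integral of $u^{p+1}$ over $B_{9\e b}(y)$ exceeds $\e_0$. At most $C_0/\e_0$ such balls can be disjoint. Therefore $\overline{B_{b/8}(x)}\backslash G$ is covered by at most $C_0/\e_0$ balls of radius $18\e b$, and its image under $y\mapsto|y-x|$ has measure at most $b/16$. It follows that
\begin{equation}\label{arc}
\int_\Gamma\mathbf 1_G\,ds\geq\frac{d(x)}{16}
\end{equation}
for every rectifiable curve $\Gamma$ joining $x$ to $\partial B_{d(x)/8}(x)$.

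Let $\tau(x)$ be the infimum of $\int_\Gamma\mathbf 1_G\,ds$ over all rectifiable curves in $\Omega$ from $x$ to $\Omega\cap B_{5r/4}(z)$. The function $\tau$ is Lipschitz in $\Omega$ and locally constant in the open set $\Omega\backslash G$, and $|D\tau|\leq\mathbf 1_G$ a.e.

Take such a curve from $x_0\notin B_{3r/2}(z)$ to $y\in B_{5r/4}(z)$. Let $x_{i+1}$ be the first point after $x_i$ at which it meets $\partial B_{d(x_i)/8}(x_i)$. The curve is a compact subset of $\Omega$ of finite length, so the construction stops at some $x_n$, and
$$
|x_n-y|\leq\frac{d(x_n)}8\leq\frac{d(y)}7\leq\frac{5r}{28}.
$$
By \eqref{arc},
$$
\int_\Gamma\mathbf 1_G\,ds\geq\frac12\sum_{i<n}|x_{i+1}-x_i|\geq\frac12\Big(\frac r4-\frac{5r}{28}\Big)=\frac r{28}.
$$
Thus $\eta=(1-28\tau/r)_+$ satisfies (c).
\end{proof}

On $G$ the energy is controlled by the minima $u_*$. For $z\in\partial\Omega$ and $r>0$ set
$$
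J(z,r)=\int_{\Omega\cap B_r(z)}\Big(\frac{u_*}{d}\Big)^m.
$$

\begin{lemma}\label{energy}
In the situation of Proposition \ref{good},
$$
\int_{G\cap B_{3r/2}(z)}\E\leq CJ(z,\tfrac74r)\qquad\forall z\in\partial\Omega,\ r>0.
$$
\end{lemma}
\begin{proof}
Let $y\in G\cap B_{3r/2}(z)$ and $s=\e d(y)$. By (b) and Proposition \ref{known} (ii) and (i),
$$
\int_{B_s(y)}\E\leq Cs^{N-m}\Big(\inf_{B_{3d(y)/4}(y)}u\Big)^m.
$$
For $x\in B_s(y)$ we have $d(x)\leq2d(y)$ and $B_{d(x)/2}(x)\subset B_{3d(y)/4}(y)$, so the last infimum is at most $u_*(x)$. Hence
$$
\int_{B_s(y)}\E\leq C\int_{B_s(y)}\Big(\frac{u_*}d\Big)^m.
$$
All these balls lie in $\Omega\cap B_{7r/4}(z)$, and the Besicovitch covering theorem gives the result.
\end{proof}

\section{Liouville-type results}\label{lio}

In the first three subsections $u$ is a nonnegative solution of \eqref{P}. Since $Du$ need not have a trace on $\partial\Omega$, we define the flux in a ball $B$ by
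$$
\Phi(B)=\limsup_{h\to0^+}\frac1h\int_{S_h\cap B}|Du|^m.
$$

\subsection{An upper bound for the flux}

\begin{proposition}\label{upper}
If $\eta\geq0$ is Lipschitz in $\Omega$ and has bounded support, then
$$
\limsup_{h\to0^+}\frac1h\int_{S_h}\eta|Du|^m\leq C\int_\Omega|D\eta|\,\E.
$$
\end{proposition}
\begin{proof}
Extend $\eta$ to a nonnegative Lipschitz function with compact support in $\RN$. The translate $u_h(x)=u(x-he_N)$ vanishes a.e. in $\{\rho<h\}$. Hence $\eta(u-u_h)/h$ is an admissible test function, by Remark \ref{rem}.

The convexity of $H$ gives
$$
\langle DH(Du),Du-Du_h\rangle\geq H(Du)-H(Du_h).
$$
In $S_h$ we have $Du_h=0$ a.e., and by \eqref{str} the left-hand side exceeds the right-hand side there by $(m-1)H(Du)$. After a change of variables in the integral of $\eta H(Du_h)$, we obtain
\begin{equation}\label{dq}
\begin{split}
\frac{m-1}h\int_{S_h}\eta H(Du)\leq{}&\int\frac{\eta(x+he_N)-\eta(x)}hH(Du)\\
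&+\int\frac{u-u_h}h\Big(\eta u^p-\langle DH(Du),D\eta\rangle\Big).
\end{split}
\end{equation}
As $h\to0^+$, the difference quotients of $\eta$ converge boundedly a.e., and those of $u$ converge in $L^m_{loc}(\RN)$. Integrating $\eta u^pD_Nu$ by parts, we find that the right-hand side of \eqref{dq} tends to
$$
\int_\Omega D_N\eta\Big(H(Du)-\frac{u^{p+1}}{p+1}\Big)-D_Nu\,\langle DH(Du),D\eta\rangle .
$$
The conclusion follows from \eqref{str}.
\end{proof}

\subsection{A lower bound for the flux}

The next estimate plays the role of the Hopf lemma, which fails pointwise at a corner. It uses only that $u$ is a supersolution of $\A u=0$.

\begin{proposition}\label{lower}
For every $x\in\Omega$ and $0<h\leq d(x)$,
\begin{equation}\label{hopf}
\Big(\frac{u_*(x)}{d(x)}\Big)^m\leq\frac{C}{d(x)^{N-1}}\,\frac1h\int_{S_h\cap B_{3d(x)}(x)}|Du|^m.
\end{equation}
\end{proposition}
\begin{proof}
Write $r=d(x)$ and $B=B_{3r}(x)$. Let $k>0$ be any number such that
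\begin{equation}\label{k}
\frac1h\int_{S_h\cap B}|Du|^m\leq k^mr^{N-1-m}.
\end{equation}
It suffices to prove that $u_*(x)\leq Ck$. Set
$$
v=\log\Big(1+\frac uk\Big),\qquad\theta_h=\min\Big\{1,\frac{\rho_+}h\Big\}.
$$
Let $0\leq\eta\leq1$ be equal to $1$ in $B_{2r}(x)$ and to $0$ outside $B$, with $|D\eta|\leq1/r$. We test the equation with $\theta_h\eta^m(u+k)^{1-m}$ and discard the nonnegative term containing $u^p$. By \eqref{str},
$$
m(m-1)\lambda\int\theta_h\eta^m|Dv|^m\leq m\Lambda\int\theta_h\eta^{m-1}|Dv|^{m-1}|D\eta|+\frac{\Lambda\ell}{hk^{m-1}}\int_{S_h\cap B}|Du|^{m-1}.
$$
By H\"older's inequality, \eqref{layer} and \eqref{k}, the last term is at most $Cr^{N-m}$. Young's inequality then yields
$$
\int_{B_{2r}(x)\cap\{\rho\geq h\}}|Dv|^m\leq Cr^{N-m}.
$$
In the layer, \eqref{k} gives directly
$$
\int_{S_h\cap B}|Dv|^m\leq k^{-m}\int_{S_h\cap B}|Du|^m\leq hr^{N-1-m}\leq r^{N-m}.
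$$
Outside $\Omega$ we have $v=0$. By \eqref{ext} this happens on a fixed proportion of $B_{2r}(x)$, so the Poincar\'e inequality implies $\int_{B_{2r}(x)}v^m\leq Cr^N$. Restricting the integral to $B_{r/2}(x)$, we get $\log(1+u_*(x)/k)\leq C$.
\end{proof}

\begin{lemma}\label{thin}
For $z\in\partial\Omega$, $r>0$ and $0<\delta\leq\frac1{12}$,
$$
\int_{B_r(z)\cap\{0<d<\delta r\}}\Big(\frac{u_*}d\Big)^m\leq C\delta r\,\Phi\big(B_{5r/4}(z)\big),
$$
with $C$ independent of $\delta$.
\end{lemma}
\begin{proof}
Integrate \eqref{hopf} over $x\in B_r(z)\cap\{h\leq d<\delta r\}$. The balls $B_{3d(x)}(x)$ are contained in $B_{5r/4}(z)$. For each fixed $y$,
\begin{equation}\label{fubini}
\int_{\{x:\ |x-y|<3d(x)<3\delta r\}}\frac{dx}{d(x)^{N-1}}\leq\int_{B_{3\delta r}(y)}\frac{3^{N-1}\,dx}{|x-y|^{N-1}}=C\delta r .
\end{equation}
By Fubini's theorem,
$$
\int_{B_r(z)\cap\{h\leq d<\delta r\}}\Big(\frac{u_*}d\Big)^m\leq C\delta r\,\frac1h\int_{S_h\cap B_{5r/4}(z)}|Du|^m,
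$$
and we let $h\to0^+$.
\end{proof}

\subsection{Theorems \ref{th1}-\ref{th2}}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Let $z\in\partial\Omega$ and $r>0$. By Proposition \ref{good} (a),
\begin{equation}\label{int}
\int_{B_{2r}(z)\cap\{d\geq\delta r\}}\Big(\frac{u_*}d\Big)^m\leq C_\delta\, r^{-\sigma}\qquad\forall\delta>0.
\end{equation}
The flux in any ball is finite by Proposition \ref{upper}. Hence $J(z,r)<+\infty$, by \eqref{int} and Lemma \ref{thin}.

Apply Proposition \ref{upper} with the function $\eta$ of Proposition \ref{good} (c), and then Lemma \ref{energy}. This gives
\begin{equation}\label{fluxJ}
\Phi\big(B_{5r/4}(z)\big)\leq\frac Cr\,J(z,\tfrac74r).
\end{equation}
Combining \eqref{int}, \eqref{fluxJ} and Lemma \ref{thin}, we reach the key inequality
\begin{equation}\label{key}
J(z,r)\leq C\delta\,J(z,\tfrac74r)+C_\delta\,r^{-\sigma}\qquad\text{for $0<\delta\leq\tfrac1{12}$},
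\end{equation}
where $C$ does not depend on $\delta$.

We now absorb the first term on the right. Fix $z_0\in\partial\Omega$ and $R>0$, and set
$$
M=\sup\left\{r^\sigma J(z,r):\ z\in\partial\Omega,\ B_{2r}(z)\subset B_{2R}(z_0)\right\}.
$$
Since $\sigma\geq0$, we have $M\leq R^\sigma J(z_0,2R)<+\infty$.

Let $(z,r)$ be as in the definition of $M$, and let $\{z_i\}$ be a maximal $\frac r{32}$-separated subset of $\partial\Omega\cap B_{57r/32}(z)$. The number of these points is bounded in terms of $N$. The balls $B_{r/16}(z_i)$ cover $B_{7r/4}(z)\cap\{0<d<\frac r{32}\}$, and $B_{r/8}(z_i)\subset B_{2r}(z)$. Using \eqref{int} with $\delta=\frac1{32}$ for the remaining part of $B_{7r/4}(z)$, we infer that
\begin{equation}\label{cover}
J(z,\tfrac74r)\leq C(1+M)\,r^{-\sigma}.
\end{equation}
By \eqref{key} and \eqref{cover}, $M\leq C\delta(1+M)+C_\delta$. Choosing $\delta$ small, we obtain $M\leq C$, with $C$ independent of $R$.

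Now \eqref{fluxJ} and \eqref{cover}, with $z=z_0$ and $r=R$, give
$$
\Phi\big(B_{5R/4}(z_0)\big)\leq CR^{-1-\sigma}.
$$
Letting $R\to+\infty$, we see that $\Phi(B)=0$ for every ball $B$. Then $u_*\equiv0$ by Proposition \ref{lower}. Hence $u$ vanishes somewhere in $\Omega$, and $u\equiv0$ by Proposition \ref{known} (i).
\end{proof}

\subsection{Theorem \ref{th4}}

Here $m=2$ and $\alpha=\frac2{p-1}$. By \cite{Q} and \cite[Theorem 3.1]{PQS2}, if $1<p<p_S$ then every nonnegative solution of \eqref{heat} in $\Omega\times\R$ satisfies
\begin{equation}\label{univ}
u(x,t)\leq Cd(x)^{-\alpha}.
\end{equation}
Let $r=d(x)$ and $W=B_{r/2}(x)\times(t-r^2,t+r^2)$. In $W$ we have $u_t-\Delta u=cu$ with $0\leq c\leq Cr^{-2}$. Interior estimates for linear equations therefore give
\begin{equation}\label{loc}
\E(x,t)\leq C\Big(r^{-N-3}\iint_Wu\Big)^2\leq Cr^{-\alpha(p+1)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th4}]
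Extend $u$ by zero and assume that $0\in\partial\Omega$. Set
$$
Q_R=B_R\times(-R^2,R^2),\qquad E(R)=\iint_{Q_R}\E,\qquad\Sigma_h=S_h\times\R.
$$
Testing as in Remark \ref{rem}, we find that $u\in L^2_{loc}(\R;W^{1,2}_{loc}(\RN))$ and
\begin{equation}\label{poly}
E(R)\leq C_uR^{N+2}\qquad\text{for $R\geq1$},
\end{equation}
where $C_u$ depends on $\sup u$.

\smallskip\noindent
\textbf{Step 1: the time derivative.} Let $\zeta\in C^\infty_c(Q_{4R})$ be a standard cut-off function equal to $1$ in $Q_{3R}$. In $\Omega\times\R$ the function $v=\zeta u$ solves
$$
v_t-\Delta v=\zeta u^p+b,\qquad b=u(\zeta_t-\Delta\zeta)-2\langle D\zeta,Du\rangle .
$$
Since $u$ vanishes on a fixed proportion of $B_{4R}$, the Poincar\'e inequality gives $\iint b^2\leq CR^{-2}E(4R)$.

The function $v$ has zero lateral values and compact support, and the right-hand side is in $L^2$. By the $L^2$ theory of the heat equation, which is valid in any bounded open set, $v_t$ and $\Delta v$ belong to $L^2(\Omega\times\R)$ and are orthogonal. Hence
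$$
\iint v_t^2=\iint(\zeta u^p+b)v_t=\frac{p-1}{p+1}\iint\zeta\zeta_tu^{p+1}+\iint bv_t,
$$
and consequently
\begin{equation}\label{ut}
\iint_{Q_{3R}}u_t^2\leq CR^{-2}E(4R).
\end{equation}

\smallskip\noindent
\textbf{Step 2: upper bound for the flux.} Repeat the proof of Proposition \ref{upper} with a cut-off function $\eta(x,t)$ equal to $1$ in $Q_{2R}$ and supported in $Q_{3R}$, and integrate also in time. The only new term in \eqref{dq} is $-\iint\eta u_t(u-u_h)/h$, which tends to $-\iint\eta u_tD_Nu$. By \eqref{ut} and the Cauchy--Schwarz inequality,
\begin{equation}\label{pupper}
\limsup_{h\to0^+}\frac1h\iint_{\Sigma_h\cap Q_{2R}}|Du|^2\leq\frac CR\,E(4R).
\end{equation}

\smallskip\noindent
\textbf{Step 3: lower bound for the flux.} Fix $(x,t)\in\Omega\times\R$ and $r=d(x)$. With $x^*$ as in \eqref{ext}, consider the barrier
$$
\psi=\phi_+^K,\qquad\phi(y,s)=1-\frac{|y-x^*|^2}{16r^2}-\frac{(s-t)^2}{16r^4}.
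$$
It is supported in $\widetilde Q=B_{6r}(x)\times[t-4r^2,t+4r^2]$, and $\phi\geq\frac12$ in $W$. Where $\phi>0$,
$$
\psi_s+\Delta\psi=K\phi^{K-2}\left((K-1)|D\phi|^2+\phi\,(\phi_s+\Delta\phi)\right),\qquad|\phi_s+\Delta\phi|\leq Cr^{-2}.
$$
Moreover $|D\phi|\geq(16\ell r)^{-1}$ for $y\in\Omega$, by \eqref{ext}. We can thus fix $K=K(N,L)\geq3$ so that
$$
\psi_s+\Delta\psi\geq r^{-2}\phi_+^{K-2}\qquad\text{in $\Omega\times\R$}.
$$
Test the inequality $u_s-\Delta u\geq0$ with $\theta_h\psi$, where $\theta_h$ is as in Proposition \ref{lower}, and let $h\to0^+$. This gives
$$
r^{-2}\iint_Wu\leq C\iint u\,(\psi_s+\Delta\psi)\leq C\liminf_{h\to0^+}\frac1h\iint_{\Sigma_h\cap\widetilde Q}|Du|.
$$
Since $|\Sigma_h\cap\widetilde Q|\leq Chr^{N+1}$, the Cauchy--Schwarz inequality and \eqref{loc} yield
$$
\E(x,t)\leq\frac C{d(x)^{N+1}}\liminf_{h\to0^+}\frac1h\iint_{\Sigma_h\cap\widetilde Q}|Du|^2 .
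$$
Let $0<\delta\leq\frac16$. We integrate this inequality over $Q_R\cap\{0<d<\delta R\}$, where $\widetilde Q\subset Q_{2R}$, and use Fatou's lemma and Fubini's theorem. The integration in $t$ contributes a factor $8d(x)^2$, and the integration in $x$ is estimated as in \eqref{fubini}. By \eqref{pupper},
$$
\iint_{Q_R\cap\{0<d<\delta R\}}\E\leq C\delta R\,\liminf_{h\to0^+}\frac1h\iint_{\Sigma_h\cap Q_{2R}}|Du|^2\leq C\delta E(4R).
$$

\smallskip\noindent
\textbf{Step 4: conclusion.} Using \eqref{loc} where $d\geq\delta R$, we arrive at
$$
E(R)\leq C\delta E(4R)+C_\delta R^{2-\sigma}.
$$
Choose $\delta$ so that $C\delta\leq4^{-N-3}$ and iterate. In view of \eqref{poly}, we obtain $E(R)\leq CR^{2-\sigma}$. Since $\sigma>0$, letting $R\to+\infty$ in \eqref{ut} shows that $u_t\equiv0$. Then
$$
\int_{B_R}\E=\frac{E(R)}{2R^2}\leq CR^{-\sigma}\to0,
$$
and $u\equiv0$.
\end{proof}

\section{A priori estimates}\label{apr}

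We follow the blow-up method of \cite{GS2,PQS2}, and begin by describing the limit domains. Let $U$ be a bounded Lipschitz domain, let $x_j\in U$ with $x_j\to\bar x$, and let $\mu_j\to0^+$. Set $U_j=\mu_j^{-1}(U-x_j)$. Along a subsequence, one of two cases occurs.

\smallskip\noindent
\textbf{Case 1:} $\operatorname{dist}(x_j,\partial U)/\mu_j\to+\infty$. Then every ball is eventually contained in $U_j$, and we put $\Omega_\infty=\RN$.

\smallskip\noindent
\textbf{Case 2:} $\operatorname{dist}(x_j,\partial U)/\mu_j$ is bounded. Then $\bar x\in\partial U$. After a rotation, $U$ coincides near $\bar x$ with the epigraph of a Lipschitz function $\gamma$. In any fixed ball, $U_j$ eventually coincides with the epigraph of
$$
\gamma_j(y')=\frac{\gamma(x_j'+\mu_jy')-(x_j)_N}{\mu_j}.
$$
These functions have the same Lipschitz constant as $\gamma$, and $\gamma_j(0)$ is bounded. A subsequence converges locally uniformly to a Lipschitz function, whose epigraph we call $\Omega_\infty$.

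\smallskip
In both cases, compact subsets of $\Omega_\infty$ are eventually contained in $U_j$, and points outside $\overline{\Omega_\infty}$ are eventually outside $U_j$. Note that (H) and (E) are preserved by rotations.

\subsection{Theorem \ref{th3}}

\begin{proof}[Proof of Theorem \ref{th3}]
By compactness, the functions $H(x,\cdot)$ satisfy \eqref{str} with constants independent of $x$. In particular, solutions are continuous in $\overline U$. Suppose that there are solutions $u_j$ with $M_j=u_j(x_j)=\max u_j\to+\infty$ and $x_j\to\bar x$. Set
$$
\mu_j=M_j^{-1/\alpha},\qquad v_j(y)=M_j^{-1}u_j(x_j+\mu_jy),
$$
and extend $v_j$ by zero outside $U_j$. Then $0\leq v_j\leq v_j(0)=1$ and
$$
\dv D_\xi H(x_j+\mu_jy,Dv_j)+g_j=0\quad\text{in $U_j$},\qquad g_j(y)=M_j^{-p}f(x_j+\mu_jy,M_jv_j(y)).
$$
By the assumption on $f$, the difference $g_j-a(x_j+\mu_jy)v_j^p$ tends to zero uniformly.

The H\"older estimates up to the boundary show that a subsequence of $v_j$ converges locally uniformly in $\RN$. The limit $v$ satisfies $0\leq v\leq v(0)=1$ and vanishes outside $\Omega_\infty$. By Lemma \ref{stab},
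$$
\dv D_\xi H(\bar x,Dv)+a(\bar x)v^p=0\quad\text{in $\Omega_\infty$}.
$$
The function $a(\bar x)^{1/(p-m+1)}v$ then contradicts (E) in Case 1. In Case 2 it contradicts Theorem \ref{th2}, in view of Remark \ref{rem}.
\end{proof}

\subsection{Theorem \ref{th5}}

\begin{proof}[Proof of Theorem \ref{th5}]
Write $\beta=\frac1{p-1}$. If the estimate fails, there are solutions $u_j$ in $U\times(0,T_j)$ and points $(\bar x_j,\bar t_j)$ such that
$$
u_j(\bar x_j,\bar t_j)\geq js_j^{-\beta},\qquad s_j=\tfrac12\min\{1,\bar t_j,T_j-\bar t_j\}.
$$
Let $(x_j,t_j)$ maximize $(s_j-|t-\bar t_j|)^\beta u_j(x,t)$ over $\overline U\times[\bar t_j-s_j,\bar t_j+s_j]$. Set $M_j=u_j(x_j,t_j)$ and $\mu_j=M_j^{-1/(2\beta)}$. Then $M_j\geq j$ and $s_j-|t_j-\bar t_j|\geq j^{p-1}\mu_j^2$. Hence
$$
v_j(y,s)=M_j^{-1}u_j(x_j+\mu_jy,\,t_j+\mu_j^2s)
$$
solves \eqref{heat} for $y\in U_j$ and $|s|<\frac12j^{p-1}$, and satisfies $0\leq v_j\leq2^\beta$ there, with $v_j(0,0)=1$.

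Extend $v_j$ by zero. By the H\"older estimates up to the lateral boundary and interior regularity, a subsequence converges locally uniformly to a bounded nonnegative solution $v$ of \eqref{heat} in $\Omega_\infty\times\R$. It vanishes on $\partial\Omega_\infty\times\R$, and $v(0,0)=1$. This contradicts the Liouville theorem of \cite{Q} in Case 1, and Theorem \ref{th4} in Case 2.
\end{proof}

\appendix
\section{Appendix}

For completeness we include the stability property used above. The proof is the classical monotonicity argument of Minty.

\begin{lemma}\label{stab}
Let $H_j(y,\cdot)$ satisfy {\rm(H)} and \eqref{str} with fixed constants, and let $D_\xi H_j(y,\xi)\to DH(\xi)$ locally uniformly in $V\times\RN$. Suppose that $v_j$ solves
$$
\dv D_\xi H_j(y,Dv_j)+g_j=0\quad\text{in $V$},
$$
and that $v_j\to v$ and $g_j\to g$ locally uniformly, with $v$ and $g$ continuous. Then $\A v+g=0$ in $V$.
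\end{lemma}
\begin{proof}
By the Caccioppoli inequality, $Dv_j\rightharpoonup Dv$ in $L^m_{loc}(V)$. Along a subsequence, $X_j=D_\xi H_j(y,Dv_j)$ converges weakly in $L^{m/(m-1)}_{loc}(V)$ to a field $X$ with $\dv X+g=0$.

Let $0\leq\eta\in C^\infty_c(V)$. Testing with $\eta(v_j-v)$ shows that $\int\eta\langle X_j,Dv_j\rangle\to\int\eta\langle X,Dv\rangle$. By convexity, for every $\xi\in\RN$,
$$
0\leq\int\eta\,\langle X_j-D_\xi H_j(y,\xi),Dv_j-\xi\rangle\ \longrightarrow\ \int\eta\,\langle X-DH(\xi),Dv-\xi\rangle .
$$
Hence, at almost every point, $\langle X-DH(\xi),Dv-\xi\rangle\geq0$ for all $\xi$. Taking $\xi=Dv-tw$ with $w\in\RN$ arbitrary and letting $t\to0^+$, we get $X=DH(Dv)$.
\end{proof}

\end{document}
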